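# Nonlinear asymptotic stability of vortex sheets of arbitrary amplitude for the Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar vortex sheets for the hard-sphere Boltzmann equation in $\mathbb T^2\times\mathbb R$. Each sheet has a self-similar viscous wave. We prove that this wave, if initially wide enough, is time-asymptotically stable in the maximum norm under small $H^3$ perturbations with polynomial velocity tails. Neither the jump of the tangential velocity nor the ratio of the temperatures is restricted. Friction heats the layer and changes its viscosity, so the linearized problem is a strongly coupled parabolic system. We find a Lyapunov functional for its anti-derivatives that works at every amplitude. The heated layer also expands and radiates sound, which we describe by two shifted weak shocks of strength $t^{-1/3}$.

## 1. Introduction

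The Boltzmann equation for a gas of hard spheres reads
$$\partial_tF+\xi\cdot\nabla F=Q(F,F),\qquad x\in\Omega:=\mathbb T^2\times\mathbb R,\quad \xi\in\mathbb R^3,\tag{1.1}$$
where
$$Q(F,F)=\frac1{4\pi}\iint_{\mathbb R^3\times\mathbb S^2}|\xi-\xi_*|(F'F_*'-FF_*)\,de\,d\xi_*,\qquad \xi',\xi_*'=\frac{\xi+\xi_*}2\pm\frac{|\xi-\xi_*|}2e .$$
Its equilibria are the Maxwellians $M[\rho,\mathbf u,\theta]=\rho(2\pi\theta)^{-3/2}e^{-|\xi-\mathbf u|^2/2\theta}$. Its fluid limit is the Euler system of a monatomic gas, with pressure $p=\rho\theta$. After a Galilean transformation, a planar vortex sheet of that system takes the form
$$(\rho,\mathbf u,\theta)=\big(\rho_\pm,(\pm w_0\mathbf e,0),\theta_\pm\big)\ \text{ for }\pm x_3>0,\qquad \rho_+\theta_+=\rho_-\theta_-=:\bar p,\tag{1.2}$$
where $w_0>0$ and $\mathbf e\in\mathbb R^2$ is a unit vector.

The stability of fluid waves for (1.1) has been studied mainly through the macro-micro decomposition [17, 19]. See [19, 5] for shocks, [18, 22] for rarefaction waves, [13, 12] for contact waves, and [23] for their superposition. Recent work treats the hydrodynamic limit to Riemann solutions [4] and planar entropy waves for the Landau equation [6]. The contact waves in these papers are weak and carry no jump of the tangential velocity. We know of no time-asymptotic stability theorem for the Boltzmann equation near (1.2), even for small $w_0$.

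For the isentropic Navier–Stokes equations, Huang, Xin, Xu and Yuan [11] proved the stability of vortex sheets of any amplitude. They replace smallness of the amplitude by largeness of the initial width. They then remove the large linear terms from the anti-derivative system by a new variable, the momentum anti-derivative minus the background velocity times the mass anti-derivative. We use both ideas. Their model has no temperature, however, so its viscous wave solves the heat equation and radiates nothing.

*Viscous wave.* The viscosity and heat conductivity of hard spheres are $\mu=\mu_0\sqrt\theta$ and $\kappa=\kappa_0\sqrt\theta$. Let $k=2\kappa_0/(5\mu_0)$ be the inverse Prandtl number. In the mass coordinate $y$ and at the constant pressure $\bar p$, the tangential velocity $\bar w\mathbf e$ and the enthalpy $\bar h=\frac52\bar\theta$ of the layer obey
$$\bar w_t=(D\bar w_y)_y,\qquad \bar h_t=k(D\bar h_y)_y+D\bar w_y^2,\qquad D=\mu_0\bar p\,\bar\theta^{-1/2}.\tag{1.3}$$
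For $\Lambda\ge1$, put $\tau=t+\Lambda$, $r=y/\sqrt\tau$ and $\bar v=\bar\theta/\bar p$.

**Lemma 1.1.** (i) One has $1.38<k<1.63$.

(ii) For every sheet (1.2), the system (1.3) has a smooth solution $(\bar w,\bar h)(r)$ with $\bar w'>0$, $\inf\bar h>0$ and limits $(\pm w_0,\frac52\theta_\pm)$. All its derivatives have Gaussian decay. Moreover,
$$|\bar w'|+|\bar h'|\lesssim\Gamma^{-1},\qquad \Gamma(r):=\exp\int_0^r\frac{r'\,dr'}{2kD}.$$

The proof is in Appendix A. We fix such a solution and set $M^{\rm vs}(t,y)=M[1/\bar v,(\bar w\mathbf e,0),\bar\theta]$.

Three difficulties arise.

1. The system (1.3) is fully coupled, and widening the layer does not weaken the coupling. Its linear stability at every amplitude is the main new point of this paper. We form the analogue of the variable of [11] for the total enthalpy, and find a weighted norm whose dissipation is a sum of nonnegative quadratic forms (Lemma 4.2).

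2. The heated layer expands like a piston and radiates sound, as in the compressible Rayleigh problem studied formally by Van Dyke [21]. This sound is unbounded in $L^2$ and steepens. We include it in the ansatz and control its fronts by weights and shifts, following Kang, Vasseur and Wang [14, 15].

3. No single Maxwellian is a suitable velocity weight when the temperature varies strongly. We use the decomposition of Caflisch [2] with polynomial weights, in the spirit of [9, 7].

Fix $N\ge10$. Write $|f|$ and $|f|_\pm$ for the $L^2_\xi$ norms of $\langle\xi\rangle^Nf$ and $\langle\xi\rangle^{N\pm1/2}f$. Write $\|f\|_{H^j}$ and $\|f\|_{H^j,\pm}$ for the corresponding Sobolev norms in $x$, omitting $H^0$. The zero mode $f^\flat$ is the average of $f$ over $\mathbb T^2$, and $f^\sharp=f-f^\flat$. The mass coordinate $y(t,x_3)$ of a solution is defined by
$$dy=\rho^\flat dx_3-(\rho u_3)^\flat dt,\qquad y(0,0)=0.$$
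Finally, $M_0(x_3)$ denotes $M^{\rm vs}(0,\bar y)$, where $x_3=\int_0^{\bar y}\bar v(0,y')\,dy'$.

**Theorem 1.2.** For every vortex sheet (1.2) there are positive constants $\Lambda_0,\delta_1,C$ with the following property. Suppose that
$$\Lambda\ge\Lambda_0,\qquad F_0\ge0,\qquad \delta_0:=\|F_0-M_0\|_{H^3}\le\delta_1 .$$
Then (1.1) has a unique global solution $F\ge0$ with datum $F_0$ such that $F-M_0$ is continuous in time for $\|\cdot\|_{H^3}$ and locally square integrable in time for $\|\cdot\|_{H^3,+}$. It satisfies
$$\sup_{t,x}\big|F-M^{\rm vs}(t,y(t,x_3))\big|\le C(\delta_0+\Lambda^{-1/8}),\qquad \lim_{t\to\infty}\sup_x\big|F-M^{\rm vs}(t,y(t,x_3))\big|=0.\tag{1.4}$$
Moreover, $\|F-M^{\rm vs}\|^2\sim\log t$ for large $t$.

**Remark 1.3.** The numbers $w_0$ and $\theta_+/\theta_-$ are arbitrary, and no zero-mass condition is imposed. The last assertion shows that $M^{\rm vs}$ is not stable in $L^2$.

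**Remark 1.4.** As in [12], the layer is located by the mass coordinate. In physical space, (1.4) gives uniform convergence to the two end Maxwellians on $\{\pm x_3\ge\alpha t\}$, for every $\alpha>0$. We claim no decay rate. Thin initial layers and non-periodic transverse variables are not covered.

*Notations.* Constants depend only on $N$ and the viscous wave, and never on $\Lambda$ or time. We write $A\sim B$ if $A\lesssim B\lesssim A$. For functions of $y$, $\|\cdot\|$ is the $L^2(dy)$ norm. We set
$$\omega=\tau^{-1/2}e^{-c_0r^2},$$
with $c_0>0$ so small that $\tau^{-1}\Gamma^{-1}\lesssim\omega^2$. Then $|\partial_y(\bar w,\bar h)|\lesssim\omega$. Decreasing $c_0$, we also have $|\partial_t(\bar w,\bar h)|+|\partial_y^2(\bar w,\bar h)|\lesssim\omega^2$.

**Outline of the paper.** Section 2 constructs the ansatz, and Section 3 reformulates the problem. Section 4 proves the linear stability of the layer. Section 5 contains the a priori estimates, and Section 6 completes the proof.

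## 2. Construction of Ansatz

Let $s=\frac32\log\theta+\log v$ be the entropy, $p=\theta/v$, and $v_\pm=1/\rho_\pm$. The normal velocity induced by the layer is $\bar u=\int_{-\infty}^y\bar v_t\,dy'$. By (1.3),
$$\bar u(t,+\infty)=J\tau^{-1/2},\qquad J=\frac2{5\bar p}\int_{\mathbb R}D\bar w'^2\,dr>0 .$$
This jump must be carried away by sound.

We describe the wave that moves to the right, and often omit its index $+$. The left wave is its mirror image under $(y,u)\to(-y,-u)$, built on the left state. Terms attached to one wave are understood to be accompanied by their mirror images. Put
$$c=\Big(\frac{5\bar p}{3v_+}\Big)^{1/2},\qquad \mathfrak u=\frac{3v_+}4,\qquad 2\nu=\frac43D_++\frac{4\kappa_+}{15v_+},\tag{2.1}$$
where $D_+$ and $\kappa_+$ are the values at the right state. The simple waves through that state are
$$p^+(b)=\bar p\,(1+b/c)^{5/4},\qquad v^+(b)=v_+(1+b/c)^{-3/4},\qquad u^+(b)=\int_0^b\frac{(p^+)'(b')}{c+b'}\,db'.$$
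Their derivatives at $b=0$ are $c\mathfrak u$, $-\mathfrak u/c$ and $\mathfrak u$. For any function $b(t,y)$,
$$(v^+_t-u^+_y,\ u^+_t+p^+_y)=\big((v^+)',(u^+)'\big)\,\big(b_t+(c+b)b_y\big).\tag{2.2}$$

Define $A_\pm>0$ by the matching conditions
$$c_+\mathfrak u_+A_+=c_-\mathfrak u_-A_-,\qquad \mathfrak u_+A_++\mathfrak u_-A_-=J.\tag{2.3}$$
Let $B(t,y)>0$ be the unique root of
$$y=(c+B)\tau-cA^2B^{-2}.\tag{2.4}$$
This is an expansive solution of $B_t+(c+B)B_y=0$. We cut it off by a Burgers shock with position $X(t)$ and strength $\varepsilon(t)=B(t,X(t))$, where
$$\dot X=c+\varepsilon/2+\gamma,\qquad X(0)=\Lambda^{3/4}.\tag{2.5}$$
The shift velocity $\gamma(t)$ will be chosen in (3.4). Set
$$z=\frac{\varepsilon(y-X)}{2\nu},\qquad H=\frac1{1+e^z},\qquad b=BH,\qquad \varrho=-\varepsilon H_y=\frac{\varepsilon^2}{2\nu}H(1-H).$$
Note that $\int\varrho\,dy=\varepsilon$.

*Ansatz.* Let $\chi(r)\in[0,1]$ be smooth, equal to $0$ for $r\le-1$ and to $1$ for $r\ge1$. The ansatz has the entropy $\bar s$ and the tangential velocity $\bar w\mathbf e$ of the layer, and
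$$\tilde p=\chi p^++(1-\chi)p^-,\qquad \tilde u=\chi u^++(1-\chi)u^-+\bar u-\chi J\tau^{-1/2}.$$
Thus $\tilde v=\bar v(\tilde p/\bar p)^{-3/5}$ and $\tilde\theta=\bar\theta(\tilde p/\bar p)^{2/5}$. We write
$$\varepsilon_*=(t+\Lambda^{3/2})^{-1/3},\qquad R=B_yH+\varepsilon^2e^{-|z|/2},\qquad \bar\kappa=\kappa(\bar\theta).$$
Observe that $\tau^{-1/2}\lesssim\varepsilon_*\le\tau^{-1/3}$.

**Lemma 2.1.** Assume that $\Lambda$ is large, that $|\gamma|\le c/2$, and that, for a fixed $K_0$,
$$K_0^{-1}\le\varepsilon/\varepsilon_*\le K_0.\tag{2.6}$$

(i) One has $|\tilde p-\bar p|+|\tilde u|\lesssim\varepsilon$ and $|\partial_{t,y}(\tilde p,\tilde u)|\lesssim R+\omega^2\lesssim\varepsilon^2$. Furthermore,
$$\|R\|^2\lesssim\varepsilon^3,\qquad \|\omega(\tilde p-\bar p)\|^2+\|\partial_y^2(\tilde p,\tilde u)\|_{H^1}^2\lesssim\tau^{-3/2},\qquad \tilde u_y\ge-\mathfrak u\varrho-C(\varepsilon^2\varrho^{1/2}+\omega^2).$$

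(ii) Let $E=\gamma\varrho-\nu\varrho_y$. Up to errors whose $L^1(dy)$ norm is $O(\tau^{-1}+\varepsilon^2|\gamma|)$,
$$e_1:=\tilde v_t-\tilde u_y=-\frac{\mathfrak u}cE,\qquad e_2:=\tilde u_t+\tilde p_y=\mathfrak uE,$$
$$(D\tilde u_y)_y=-D_+\mathfrak u\varrho_y,\qquad (\bar\kappa\tilde p_y)_y=-\kappa_+c\,\mathfrak u\varrho_y.$$

*Proof.* Differentiating (2.4) gives
$$B_y=(\tau+2cA^2B^{-3})^{-1},\qquad |B_{yy}|+|B_{yyy}|\lesssim\tau^{-2/3}B_y,\qquad \dot\varepsilon=(\gamma-\varepsilon/2)B_y(t,X).\tag{2.7}$$
Since $(B^{-2})_y\ge-1/(cA^2)$, we have $B\le2\varepsilon$, and hence $B_y\lesssim\varepsilon^3$, for $y\le X+\frac34cA^2\varepsilon^{-2}$. Beyond that point, $z\gtrsim1/\varepsilon$ and $B_y\le\tau^{-1}\lesssim\varepsilon^3z$. Therefore
$$B_y\lesssim\varepsilon^3(1+\max(z,0)),\qquad |B-\varepsilon|\lesssim\varepsilon^2(1+z^2),\qquad |\dot\varepsilon|\lesssim\varepsilon^3(\varepsilon+|\gamma|).$$
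Also $\int B_yH\,dy=\int B|H_y|\,dy\lesssim\varepsilon$. Using $-\nu\varrho_y=\varepsilon(\frac12-H)\varrho$, we obtain
$$\begin{aligned}
b_t+(c+b)b_y&=-BB_yH(1-H)+B\big(BH-\tfrac\varepsilon2-\gamma\big)H_y+BH'(z)\,z\dot\varepsilon/\varepsilon\\
&=E+O\big(\varepsilon^3(\varepsilon+|\gamma|)e^{-|z|/2}\big),\\
b_y&=B_yH-\varrho+O(\varepsilon^3e^{-|z|/2}),\\
b_{yy}&=-\varrho_y+O\big(\tau^{-2/3}B_yH+\varepsilon^4e^{-|z|/2}\big),
\end{aligned}$$
and $|b_{yy}|+|b_{yyy}|\lesssim\varepsilon R$. Together with (2.2), this proves all the assertions for the simple wave alone.

It remains to estimate the interaction with the layer. By (2.5), $X\ge2c_1\tau^{3/4}$ for some $c_1>0$. For $|y|\ge c_1\tau^{3/4}$, the layer differs from its end states by a Gaussian times $e^{-\sqrt\tau/C}$. For $|y|\le c_1\tau^{3/4}$, we have $|z|\gtrsim\tau^{1/4}$, and (2.4) gives
$$b=A\tau^{-1/2}+O\big((1+|r|)\tau^{-1}\big),\qquad |b_t|+|b_y|\lesssim\tau^{-3/2}.$$
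By (2.3), $p^+-p^-$ and $u^+-u^--J\tau^{-1/2}$ are therefore $O(\tau^{-1})$ on the support of $\chi'$. Since $\bar v_t=\bar u_y$, every interaction term in (ii) is bounded by $\tau^{-3/2}$ times a Gaussian in $r$. This includes $(\bar u-\chi J\tau^{-1/2})_t$. Such terms have $L^1$ norm $O(\tau^{-1})$. The same bounds complete (i). ∎

## 3. Reformulated Problems

Let $\mathbf W=\int(1,\xi,|\xi|^2/2)F\,d\xi$, and let $U=(\rho,\mathbf u,\vartheta)$ be the corresponding state. Put $M=M[U]$ and $G=F-M$. A function is *microscopic* if these five moments vanish. Let $P$ be the projection onto the span of $(1,\xi,|\xi|^2)M$ along the microscopic functions. We regard $Q$ as a symmetric bilinear map and set $L=2Q(M,\cdot)$. Then
$$\partial_tG+\mathcal A_U(\nabla U)=LG+Q(G,G)-(I-P)(\xi\cdot\nabla G),\tag{3.1}$$
where, with $\hat\xi=\xi-\mathbf u$,
$$\mathcal A_U(\nabla U)=(I-P)(\xi\cdot\nabla M)=\frac M\vartheta\Big\{\Big(\hat\xi\otimes\hat\xi-\frac{|\hat\xi|^2}3I\Big):\nabla\mathbf u+\Big(\frac{|\hat\xi|^2}{2\vartheta}-\frac52\Big)\hat\xi\cdot\nabla\vartheta\Big\}.$$

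The Chapman–Enskog term $G_0=L^{-1}\mathcal A_U(\nabla U)$ has stress $-\mu(\nabla\mathbf u+\nabla\mathbf u^T-\frac23\operatorname{div}\mathbf u\,I)$ and heat flux $-\kappa\nabla\vartheta$. It is linear in $\nabla U$, with coefficients that are smooth in $U$ for the norm $|\cdot|_+$ (Appendix B). The remainder $G_1=G-G_0$ is microscopic and solves
$$(\partial_t+\xi\cdot\nabla)G_1=LG_1+Q(G,G)+P(\xi\cdot\nabla G)-(\partial_t+\xi\cdot\nabla)G_0.\tag{3.2}$$

*Zero modes.* Let $(1/v,(\mathbf w,u),\theta)$ be the state with moments $\mathbf W^\flat$, and let $\hat G=F^\flat-M[1/v,(\mathbf w,u),\theta]$. With $\hat\xi=\xi-(\mathbf w,u)$, put
$$(\Sigma,\Pi)=\int\hat\xi_3\,\hat\xi\,\hat G\,d\xi,\qquad q=\frac12\int\hat\xi_3|\hat\xi|^2\hat G\,d\xi.$$
In the variables $(t,y)$, the averaged conservation laws are exactly
$$v_t=u_y,\qquad u_t+p_y=-\Pi_y,\qquad \mathbf w_t=-\Sigma_y,\qquad \theta s_t=-q_y-\Pi u_y-\Sigma\cdot\mathbf w_y.\tag{3.3}$$

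The perturbation is $\Phi=(\phi,\psi,\sigma,\beta)$, where
$$\phi=\log(p/\tilde p),\qquad \psi=u-\tilde u,\qquad \sigma=s-\bar s,\qquad \beta=\mathbf w-\bar w\mathbf e.$$
We also use
$$\Phi_0=(\phi,\psi,\sigma),\qquad \zeta=\log(\theta/\tilde\theta)=\tfrac25(\sigma+\phi),\qquad \Phi^\perp=(\phi-c\psi/\bar p,\ \sigma,\ \beta).$$
The vector $\Phi^\perp$ is the part of $\Phi$ transversal to the shock. We choose
$$\gamma=\bar\psi/\mathfrak u,\qquad \bar\psi=\varepsilon^{-1}\int\varrho\,\psi\,dy.\tag{3.4}$$
Then (2.5) and its mirror image form a locally Lipschitz system of ordinary differential equations. Moreover,
$$\varepsilon\gamma^2\lesssim\int\varrho\psi^2dy,\qquad |\gamma|\lesssim\min\big(\|\psi\|_\infty,\ \varepsilon^{1/2}\|\psi\|\big).$$

Let $K$ be a compact convex neighborhood of the range of the viscous wave, inside $\{\rho,\vartheta>0\}$. Put $\delta^2=\delta_0^2+\Lambda^{-1/4}$ and
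$$\begin{aligned}
\mathcal E^2=\delta^2&+\sup_{t\le T}\big(\|\Phi\|^2+\|G\|^2+\|\nabla F\|_{H^2}^2\big)+\int_0^T\big(\|G_1\|_+^2+\|\nabla G\|_+^2+\|\nabla^2F\|_{H^1,+}^2\big)dt\\
&+\int_0^T\!\!\int\Big(|\Phi_y|^2+\omega^2|\Phi_0|^2+\varrho|\Phi|^2+\varepsilon^{-1/2}\varrho|\Phi^\perp|^2\Big)dy\,dt .
\end{aligned}$$

**Proposition 3.1 (Local existence).** Suppose that $U_*:\Omega\to K$ and $F_0\ge0$, and that $\delta'=\|\nabla U_*\|_{H^3}+\|F_0-M[U_*]\|_{H^3}$ is small. Then (1.1) has a unique solution $F\ge0$ on $[0,1]$. The norms of $F-M[U_*]$ in $C_t(H^3)$ and $L^2_t(H^3,+)$ are $O(\delta')$.

**Proposition 3.2 (A priori estimates).** There are constants $K_0,e_0,C$ with the following property. Suppose that on $[0,T]$ one has $U\in K$, (2.6), $\mathcal E\le e_0$ and $\|\Phi(0)\|\lesssim\delta$. Then $\mathcal E\le C\delta$, and (2.6) holds with $K_0/2$ in place of $K_0$.

The next two lemmas and Proposition 3.1 are proved in Appendix B.

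**Lemma 3.3.** One has $|Q(f,f')|_-\lesssim|f|\,|f'|_++|f|_+|f'|$. There is a cutoff $\mathcal C(\xi)=C\mathbf 1_{|\xi|\le C}$ such that, for $U\in K$,
$$\langle(\mathcal C-L)f,f\rangle\gtrsim|f|_+^2$$
in the inner product of $|\cdot|$.

**Lemma 3.4.** Let $U\in K$ and $|\partial_tU|+|\nabla U|\le\eta$, with $\eta$ small. If $(\partial_t+\xi\cdot\nabla)f=Lf+S$, then
$$\sup_t\|f\|^2+\int_0^T\|(I-P)f\|_+^2\,dt\lesssim\eta\int_0^T\|Pf\|^2dt+\frac1\eta\Big(\|f(0)\|^2+\int_0^T\|S\|_-^2\,dt\Big).$$

## 4. Linear Stability of the Viscous Wave

Let $g=D\bar w_y$ be the shear stress of the layer. The linearization of (1.3), with sources, is
$$m_t=\Big(Dm_y-\frac{gn}{2\bar h}\Big)_y+f_1,\qquad n_t=k(Dn)_{yy}+2gm_y-\frac{g\bar w_y}{2\bar h}n+f_2.\tag{4.1}$$
For a function $V(t,y)$, set $[V]^2=\sup_t\|V\|^2+\int_0^T(\|V_y\|^2+\|\omega V\|^2)\,dt$.

**Proposition 4.1.** Let $(m,n)\in C_tL^2\cap L^2_tH^1$ solve (4.1), with $(f_1,f_2)=\mathbf f_y+\omega\mathbf f'+\mathbf f''$. Then
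$$[(m,n)]^2\lesssim I_0:=\|(m,n)(0)\|^2+\|(\mathbf f,\mathbf f')\|_{L^2_tL^2_y}^2+\|\mathbf f''\|_{L_t^{4/3}L_y^1}^2 .$$

In the variable $V=(m,n+\bar wm)$, the system is conservative:
$$V_t=(\mathbf AV_y+\mathbf BV)_y+\mathbf F,\qquad \mathbf A=D\begin{pmatrix}1&0\\(1-k)\bar w&k\end{pmatrix},\qquad \Gamma|\mathbf B|^2\lesssim\omega^2.\tag{4.2}$$
Its two fluxes are $j=Dm_y-gn/(2\bar h)$ and $k(Dn)_y+\bar wj+gm$. The source $\mathbf F=(f_1,f_2+\bar wf_1)$ has the same form as $(f_1,f_2)$.

*New variable.* Consider first the homogeneous system, and write $V=\mathbf Y_y$ with $\mathbf Y=(Y,Y_2)$. Following [11], introduce
$$Z=Y_2-\bar wY,\qquad\text{so that}\qquad n=Z_y+\bar w_yY.$$
We pass to the variables $\varsigma=\log\tau$ and $r$. Until the end of Lemma 4.2 we drop the bars, and $g=Dw'$. Then
$$\begin{aligned}
Z_\varsigma&=k\Gamma^{-1}(\Gamma DZ')'+(k+1)gY'+(k-1)g'Y,\\
Y_\varsigma&=DY''+\frac r2Y'-\frac g{2h}(Z'+w'Y).
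\end{aligned}\tag{4.3}$$
With $\ell=h'/h$, the profile equations read
$$g'=-\frac{rg}{2D},\qquad k(\Gamma Dh')'=-\frac{\Gamma g^2}D,\qquad D'=-\frac{D\ell}2.\tag{4.4}$$

**Lemma 4.2.** Let $1\le k\le5/2$ and
$$\mathsf E=\int\Gamma\Big(\frac{Z^2}h+\frac32Y^2\Big)dr.$$
Along (4.3), $\frac12\mathsf E_\varsigma=-\mathfrak q$, where the quadratic form $\mathfrak q$ satisfies
$$\mathfrak q\ge0,\qquad \mathfrak q\ge C^{-1}\int\Gamma(Z'^2+Y'^2)\,dr-C\mathsf E.$$

*Proof.* Put $f=Z/h$ and $\hat Y=Y'-\ell Y/2$. By the second equation in (4.4),
$$\int kf\,(\Gamma D(hf)')'=-\int\Gamma\Big(kDhf'^2+\frac{g^2f^2}{2D}\Big).$$
Next, $(\Gamma D)'=\Gamma(\frac r{2k}-\frac{D\ell}2)$ gives
$$\int\Gamma Y\Big(DY''+\frac r2Y'\Big)=\int\Gamma\Big(-D\hat Y^2-\frac{D\ell}2YY'+\frac{D\ell^2}4Y^2+\frac{k-1}{2k}rYY'\Big).$$
We integrate the two terms containing $YY'$ by parts, using $(\Gamma D\ell)'=-\Gamma\big(\frac{g^2}{kDh}+D\ell^2\big)$. The terms in $\ell^2$ cancel, and the right side becomes
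$$-\int\Gamma\Big(D\hat Y^2+\frac{g^2Y^2}{4kDh}+\frac{k-1}{4k}\Big(1+\frac{r^2}{2kD}\Big)Y^2\Big).$$

The last term of the $Y$-equation, multiplied by $Y$, equals $-\frac g2(f'+\ell f)Y-\frac{g^2Y^2}{2Dh}$. Hence the mixed terms in $\frac12\mathsf E_\varsigma$ are
$$\int\Gamma\Big((k+1)gfY'+(k-1)g'fY-\frac34g(f'+\ell f)Y\Big).$$
From these we subtract $k-\frac12$ times
$$0=\int(\Gamma gfY)'=\int\Gamma\Big(gf'Y+gfY'+\frac{k-1}kg'fY\Big).$$
What remains is $\int\Gamma\big(\frac32gf\hat Y-(k+\frac14)gf'Y+\frac{k-1}{2k}g'fY\big)$. Altogether,
$$\begin{aligned}
\mathfrak q=\int\Gamma\Big\{&\Big[kDhf'^2+\Big(k+\frac14\Big)gf'Y+\frac{3(2k+1)}{8k}\frac{g^2Y^2}{Dh}\Big]+\frac32D\Big(\hat Y-\frac{gf}{2D}\Big)^2\\
&+\frac1D\Big[\frac{g^2f^2}8+\frac{k-1}{4k}\,gf\,rY+\frac{3(k-1)}{16k^2}r^2Y^2\Big]+\frac{3(k-1)}{8k}Y^2\Big\}dr .
\end{aligned}$$
The first bracket is nonnegative if $(k+\frac14)^2\le\frac32(2k+1)$. The second is nonnegative if $0\le k-1\le\frac32$. Both conditions hold for $1\le k\le\frac52$. The other lower bound for $\mathfrak q$ follows from the same formula, since $g$ and $\ell$ are bounded. ∎

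*Proof of Proposition 4.1.* Choose a constant inner product on $\mathbb R^2$, with a large weight on the first component, for which $\mathbf A$ is positive definite. Since $\|V\|_{L^4_tL^\infty_y}\lesssim[V]$, we have $|\iint\mathbf F\cdot V|\lesssim I_0^{1/2}[V]$ for every $V$.

*Step 1.* Let $V^1$ solve $V^1_t=(\mathbf AV^1_y)_y+\mathbf F$ with $V^1(0)=V(0)$. The energy estimate gives
$$\sup_t\|V^1\|^2+\int\|V^1_y\|^2dt\lesssim I_0+I_0^{1/2}[V^1].$$
As in [10], the bounded function $\mathcal K=\int_{-\infty}^y\omega\,dy'$ satisfies $\mathcal K_t=\omega_y/(4c_0)$. Therefore
$$\frac d{dt}\int|V^1|^2\mathcal K^2+\frac1{2c_0}\|\omega V^1\|^2=2\int V^1_t\cdot V^1\mathcal K^2-\frac1{c_0}\int V^1\cdot V^1_y\,\mathcal K\omega .$$
Inserting the equation bounds $\int\|\omega V^1\|^2dt$ by the same right side. Thus $[V^1]^2\lesssim I_0$.

*Step 2.* We have $V=V^1+\mathbf Y_y$, where
$$\mathbf Y_t=\mathbf A\mathbf Y_{yy}+\mathbf B\mathbf Y_y+\mathbf BV^1,\qquad \mathbf Y(0)=0.$$
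This is (4.3) with a source of size $\tau|\mathbf BV^1|$. It is solvable in $L^2(\Gamma dr)$ by Lions' theorem. Indeed, $\int\Gamma r^2Y^2\lesssim\int\Gamma Y'^2$, so the form is bounded, and Lemma 4.2 gives the Gårding inequality.

Lemmas 1.1(i) and 4.2 allow us to use a convex combination of the two lower bounds for $\mathfrak q$. With (4.2), this gives
$$\mathsf E_\varsigma+C^{-1}\int\Gamma|\mathbf Y'|^2dr\le\frac14\mathsf E+C\tau^{3/2}\|\omega V^1\|^2.$$
Multiply by $\tau^{-1/2}=e^{-\varsigma/2}$ and integrate with respect to $d\varsigma=dt/\tau$. We get
$$\int\|\omega\mathbf Y_y\|^2dt\le\int\tau^{-3/2}\int\Gamma|\mathbf Y'|^2dr\,dt\lesssim\int\|\omega V^1\|^2dt\lesssim I_0.$$

*Step 3.* Now $\int\|\omega V\|^2dt\lesssim I_0$. Since $|\mathbf B|\lesssim\omega$, the energy estimate for (4.2) yields $[V]^2\lesssim I_0$. ∎

## 5. A Priori Estimates

We work under the hypotheses of Proposition 3.2. Note that $\Lambda^{-1/8}\le\delta\le\mathcal E$.

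Call a quantity $\mathsf Y$ *negligible* if, for every $\eta>0$, there are $C_\eta$ and $e_\eta>0$, independent of $\Lambda$, $T$ and the solution, such that
$$|\mathsf Y|\le\eta\mathcal E^2+C_\eta\delta^2\qquad\text{whenever }\mathcal E\le e_\eta.$$
Examples are $\delta\mathcal E$, $\mathcal E^3$ and $\Lambda^{-a}\mathcal E^2$ with $a>0$. If $\mathsf Y$ is negligible, so is $|\mathsf Y|^{1/2}\mathcal E$. Our aim is to show that $\mathcal E^2$ itself is negligible.

We use three classes of functions, and also let each letter denote a member of its class:

- $f\in\mathcal B$ if $\|f\|_{L^2_tL^2}\lesssim\mathcal E$;
- $f\in\mathcal N$ if $\|f\|_{L^2_tL^2}^2$ is negligible;
- $f\in\mathcal I$ if $\|f\|_{L^{4/3}_tL^1_y}^2$ is negligible.

The integrals $\iint\mathcal N\mathcal B$ and $\iint\mathcal I\,\Phi$ are negligible. Lemma 2.1 and $\int\varepsilon^4dt\lesssim\Lambda^{-1/2}$ give
$$\mathcal E\mathcal B,\quad \omega^2,\quad \omega R,\quad \varepsilon R,\quad \varepsilon^2\Phi,\quad \omega(\tilde p-\bar p),\quad \varrho^{1/2}\Phi^\perp\ \in\ \mathcal N.\tag{5.1}$$
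The errors in Lemma 2.1(ii) belong to $\mathcal I$. Moreover,
$$(R+\omega^2+|\Phi_y|+\omega|\Phi_0|)(R+\mathcal B)\subset\mathcal I.\tag{5.2}$$
Indeed, $\|R\|^2\lesssim\tau^{-1}$, and the first factor has $L^4_tL^2_y$ norm $O(\mathcal E)$.

### 5.1. Estimates of Higher-Order Derivatives and Non-Zero Modes

The Sobolev and Poincaré inequalities and the conservation laws give
$$|\nabla U|+|\partial_tU|+|G|+|\nabla G|+|\mathbf W^\sharp|+|\Phi|+|\Phi_y|\lesssim\mathcal E.$$
Since $\|\nabla\mathbf W^\sharp\|\lesssim\|\nabla^2F\|$, we have
$$\|\nabla U\|_{L^4}^4\lesssim\mathcal E^2\big(\|\nabla^2F\|^2+\|\Phi_y\|^2\big)+\tau^{-3/2}.$$
Hence $|\nabla U|^2\in\mathcal N$. It follows that $\nabla^2U$, $\nabla^3U$, $\nabla^2\partial_tU$ and $|\nabla^jG_1|_+$ for $j\le2$ belong to $\mathcal B$.

All the nonlinear terms below are bounded by
$$\mathcal R=|\nabla U|^2+\mathcal E\big(|G_1|_++|\nabla G|_++|\nabla^2F|_++|\nabla^3F|_+\big)+\big(|G|_++|\nabla G|_+\big)\big(|\nabla^2F|+|\nabla^3F|\big).$$
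We have $\mathcal R\in\mathcal N$. For the last product, use $|G|_+\lesssim|\nabla U|+|G_1|_+$. Both $|G_1|_+$ and $|\nabla G|_+$ are $O(\mathcal E)$ in $L^2_tL^\infty_x$, and the second factor is $O(\mathcal E)$ in $L^\infty_tL^2_x$.

**Lemma 5.1.** The functions $|G_1|_+$, $|\nabla G|_+$, $|\nabla^2F|_+$, $|\nabla^3F|_+$, $\mathbf W^\sharp$, $\nabla\mathbf W^\sharp$ and $\Phi_{yy}$ belong to $\mathcal N$. The quantity $\sup_t(\|G\|^2+\|\nabla F\|_{H^2}^2+\|\Phi_y\|^2)$ is negligible.

*Proof. Step 1.* For $|\alpha|=2,3$, the function $\partial^\alpha F$ solves the equation of Lemma 3.4. By Lemma 3.3, its source satisfies $|S|_-\lesssim\mathcal R$. Also $P\partial^\alpha F\in\mathcal B$, and $\eta$ may be taken as small as we wish. Hence $\sup_t\|\partial^\alpha F\|^2$ is negligible, and $|(I-P)\partial^\alpha F|_+\in\mathcal N$. Since
$$\partial^\alpha G=(I-P)\partial^\alpha F-(I-P)\partial^\alpha M,\qquad |(I-P)\partial^\alpha M|_+\lesssim\mathcal R,$$
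we get $|\partial^\alpha G|_+\in\mathcal N$.

*Step 2.* We recover $\nabla^3U$ by Kawashima's compensation argument [16]. For $|\alpha|=2$, (3.1) and Step 1 give
$$|\partial_t\partial^\alpha G+\mathcal A_U(\nabla\partial^\alpha U)|_-\in\mathcal N.$$
Pair this expression with $\mathcal A_U(\nabla\partial^\alpha U)$. In the first term, integrate by parts in $t$, and then once in $x$. This leaves boundary terms bounded by $\mathcal E\sup_t\|\nabla^2G\|$, and an integral bounded by
$$\iint\big(|\nabla^3G|+|\nabla^2G|\big)\big(|\nabla^2\partial_tU|+|\nabla^3U|\big).$$
Both are negligible.

The form $|\mathcal A_U(\nabla\partial^\alpha U)|^2$ controls $\nabla\partial^\alpha\vartheta$ and the traceless symmetric part of $\nabla\partial^\alpha\mathbf u$. Korn's identity then gives $\nabla^3(\mathbf u,\vartheta)\in\mathcal N$. The momentum equation now yields
$$\partial_t\partial^\alpha\mathbf u+(\vartheta/\rho)\nabla\partial^\alpha\rho\in\mathcal N.$$
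Pair it with $\nabla\partial^\alpha\rho$. Up to negligible boundary terms, the first term equals $\iint\operatorname{div}\partial^\alpha\mathbf u\;\partial_t\partial^\alpha\rho$, which is negligible. Thus $\nabla^3U$ and $\nabla^3\mathbf W$ belong to $\mathcal N$.

*Step 3.* By the Poincaré inequality on $\mathbb T^2$, $\nabla^j\mathbf W^\sharp\in\mathcal N$ for $j\le3$. Since $\partial_y=v\,\partial_{x_3}$, Lemma 2.1(i) gives $\Phi_{yyy}\in\mathcal N$. The inequality $\|\Phi_{yy}\|^2\le\|\Phi_y\|\|\Phi_{yyy}\|$ gives $\Phi_{yy}\in\mathcal N$, and hence $\nabla^2U\in\mathcal N$.

*Step 4.* We now know that $|\nabla^2G_1|_+\in\mathcal N$. From $\|\nabla G_1\|_+^2\lesssim\|G_1\|_+\|\nabla^2G_1\|_+$ we deduce $|\nabla G|_+\in\mathcal N$. The source in (3.2) satisfies
$$|S|_-\lesssim|\nabla^2U|+|\nabla G|+|\nabla^2G|+\mathcal R\in\mathcal N.$$
Since $PG_1=0$, Lemma 3.4 shows that $|G_1|_+\in\mathcal N$ and that $\sup_t\|G_1\|^2$ is negligible.

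The remaining suprema follow from Step 1 and the inequalities
$$\|\Phi_y\|^2\le\|\Phi\|\|\Phi_{yy}\|,\qquad \|\nabla\mathbf W\|\lesssim\|\nabla^2F\|+\|\Phi_y\|+\delta,$$
$$\|G\|\lesssim\|G_1\|+\|\nabla\mathbf W\|,\qquad \|\nabla G\|^2\lesssim\|G\|\|\nabla^2G\|.\qquad∎$$

### 5.2. Estimates of Zero Modes

We have $\hat G=G^\flat+(M-M[1/v,(\mathbf w,u),\theta])^\flat$. So $\hat G$ differs from the Chapman–Enskog term of the averaged state by $O\big((|G_1|+|\mathbf W^\sharp|+|\nabla\mathbf W^\sharp|)^\flat\big)$. Lemma 5.1 gives
$$\Pi=-\frac{4\mu(\theta)}{3v}u_y+\mathcal N,\qquad \Sigma=-\frac{\mu(\theta)}v\mathbf w_y+\mathcal N,\qquad q=-\frac{\kappa(\theta)}v\theta_y+\mathcal N,\qquad \Pi_y\in\mathcal N.\tag{5.3}$$
Let $\bar q=-kD\bar h_y$. By (5.1), we may write
$$\begin{aligned}
\Pi&=-\tfrac43D\tilde u_y+\Pi',&\qquad \Pi'&=-\tfrac43D\psi_y+\mathcal N,\\
\Sigma&=-g\mathbf e+\Sigma',& \Sigma'&=-D\beta_y+O(\omega|\Phi_0|)+\mathcal N,\\
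q&=\bar q-\tfrac25\bar\kappa\tilde p_y+q',& q'&=-\bar\kappa\bar p\,\zeta_y+O(\omega|\Phi_0|)+\mathcal N.
\end{aligned}\tag{5.4}$$
In particular, $\Pi',\Sigma',q'\in\mathcal B$. Since $\bar\theta\bar s_t=-\bar q_y+g\bar w_y$, (3.3) and (5.2) give
$$\begin{aligned}
\psi_t+(p-\tilde p)_y&=-\Pi'_y+\tfrac43(D\tilde u_y)_y-e_2,\\
\beta_t&=-\Sigma'_y,\\
\theta\sigma_t&=-q'_y+\tfrac25(\bar\kappa\tilde p_y)_y+\omega\mathcal B+\mathcal I.
\end{aligned}\tag{5.5}$$

We first show that sound leaves the layer. The weight adapts the one in [10, 11] to large variations of $\bar v$.

**Lemma 5.2.** One has $\omega\phi,\ \omega\psi\in\mathcal N$.

*Proof.* From $\phi=\frac23\sigma-\frac53\log(v/\tilde v)$, (5.5) and Lemma 2.1,
$$\phi_t+\frac{5\psi_y}{3\tilde v}=-\frac{2q'_y}{3\theta}+\mathfrak r_1,\qquad \psi_t+\tilde p\phi_y=-\Pi'_y+\mathfrak r_2,$$
where
$$|\mathfrak r_i|\lesssim|\Phi||\Phi_y|+\varepsilon^2|\Phi|+(\varepsilon+|\gamma|)\varrho+\omega\mathcal B+\mathcal I.$$
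Let $\mathsf K=\tau^{-1/2}\exp(A_0\mathcal K)$, with $A_0$ a large constant. Then $\mathsf K\sim\tau^{-1/2}$, $\mathsf K_y=A_0\omega\mathsf K$ and $|\mathsf K_t|\lesssim\tau^{-3/2}$. We compute
$$\begin{aligned}
\frac d{dt}\int\mathsf K\phi\psi={}&\int\Big[\frac56\Big(\frac{\mathsf K}{\tilde v}\Big)_y\psi^2+\frac12(\mathsf K\tilde p)_y\phi^2\Big]\\
&+\int\Big[\mathsf K_t\phi\psi+\frac23\Big(\frac{\mathsf K\psi}\theta\Big)_yq'+(\mathsf K\phi)_y\Pi'+\mathsf K(\psi\mathfrak r_1+\phi\mathfrak r_2)\Big].
\end{aligned}$$
For $A_0$ large, both coefficients in the first integral are at least $C^{-1}\omega^2-C\tau^{-1/2}\varepsilon^2$.

All other terms are negligible after integration in time, for the following reasons.

- The functions $(\mathsf K\psi/\theta)_y$, $(\mathsf K\phi)_y$ and $\mathsf K\omega\Phi$ belong to $\mathcal N$.
- The functions $\mathsf K|\Phi||\Phi_y|$ and $\mathsf K(\varepsilon+|\gamma|)\varrho$ belong to $\mathcal I$.
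- One has $\int\tau^{-1/2}\varepsilon^2dt\lesssim\Lambda^{-1/6}$.
- The boundary terms are $O(\Lambda^{-1/2}\mathcal E^2)$. ∎

**Lemma 5.3.** One has $\omega\sigma,\ \sigma_y\in\mathcal N$.

*Proof.* Put $\varpi=\log(p/\bar p)$ and
$$\hat h=\tfrac52\theta e^{-2\varpi/5}=\bar he^{2\sigma/5},\qquad \hat D=De^{-\sigma/5}.$$
Thus $\hat h$ is the enthalpy brought isentropically to the pressure $\bar p$. By (3.3),
$$\hat h_t=e^{-2\varpi/5}\big(-q_y-\Pi u_y-\Sigma\cdot\mathbf w_y\big).$$
Lemma 5.2 and (5.1) give $\omega\varpi\in\mathcal N$ and $(|\varpi|+|\sigma|)(R+\mathcal B)\subset\mathcal N$. Using these facts, (5.3) and $p_y=-u_t+\mathcal N$, we find
$$\Sigma=-\hat D\mathbf w_y+\mathcal N,\qquad q=-k\hat D\hat h_y+(j_0u)_t+\mathcal N,\qquad j_0=\frac{2kD\bar h}{5\bar p}.$$

The factor $e^{-2\varpi/5}$ can be removed. Indeed, $q-\bar q=O(R)+\mathcal B$, and
$$(e^{-2\varpi/5}-1)q_y=\big[(e^{-2\varpi/5}-1)(q-\bar q)\big]_y+O(|\varpi_y||q-\bar q|)+O(\omega^2|\varpi|)=\partial_y\mathcal N+\mathcal I+\omega\mathcal N.$$
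Similarly, the heating terms equal $\hat D|\mathbf w_y|^2+\omega\mathcal N+\mathcal I$. Hence
$$\mathbf w_t=(\hat D\mathbf w_y)_y+\partial_y\mathcal N,\qquad \big(\hat h+(j_0u)_y\big)_t=k(\hat D\hat h_y)_y+\hat D|\mathbf w_y|^2+\partial_y\mathcal N+\omega\mathcal N+\mathcal I.$$

Subtract (1.3), and set
$$m=\beta\cdot\mathbf e,\qquad n=\hat h-\bar h+(j_0u)_y.$$
By Lemma 5.1, $(j_0u)_{yy}$ and $\omega(j_0u)_y$ belong to $\mathcal N$. The quadratic remainders in the fluxes are $O(|\sigma|(|\Phi_y|+\omega|\sigma|))$ and lie in $\mathcal N$. Those in the heating are $O(|\Phi_y|^2+\omega^2\sigma^2)$ and lie in $\mathcal I$.

So $(m,n)$ solves (4.1), with sources in $\partial_y\mathcal N+\omega\mathcal N+\mathcal I$ and data of size $O(\delta)$. Proposition 4.1 gives $\omega n,n_y\in\mathcal N$, and the lemma follows. ∎

**Lemma 5.4.** The following quantity is negligible:
$$\sup_t\|\Phi\|^2+\iint\Big(\psi_y^2+|\beta_y|^2+\zeta_y^2+\varrho|\Phi|^2+\varepsilon^{-1/2}\varrho|\Phi^\perp|^2\Big).$$

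*Proof.* The relative entropy
$$\mathcal H=\tfrac12(\psi^2+|\beta|^2)+\tfrac32(\theta-\tilde\theta)+\tilde p(v-\tilde v)-\tilde\theta\sigma$$
is comparable to $|\Phi|^2$. Let $p_{\rm rel}$ and $\theta_{\rm rel}$ be the remainders of the first-order Taylor expansions of $p(v,s)$ and $\theta(v,s)$ at $(\tilde v,\bar s)$. Since $p(v,s)=e^{2s/3}v^{-5/3}$ is convex, $p_{\rm rel}\ge0$. Using $\theta_v=-p_s$, we obtain
$$\begin{aligned}
\mathcal H_t+\big(\psi(p-\tilde p)\big)_y={}&-\psi(\Pi_y+e_2)+(p-\tilde p)e_1-\beta\cdot\Sigma'_y\\
&+(1-e^{-\zeta})\theta\sigma_t-\tilde v_tp_{\rm rel}+\bar s_t\theta_{\rm rel}.
\end{aligned}\tag{5.6}$$
We multiply (5.6) by $a=1+\sqrt\varepsilon\,(1-H)$, with the mirror term added, and integrate in $y$ and $t$.

On $y\le X/2$, the function $\varrho$ is exponentially small in $\tau^{1/4}$, and its contributions are negligible. On $y\ge X/2$, the ansatz is within $O(\varepsilon)$ of the right state. There,
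$$p-\tilde p=c\psi+O\big(|\Phi^\perp|+(\varepsilon+|\Phi|)|\Phi|\big),\qquad \zeta=\frac{2c}{5\bar p}\psi+O(|\Phi^\perp|).\tag{5.7}$$
All equalities between space-time integrals below hold up to negligible terms.

*(a) Dissipation.* We have $a_y=\varrho/\sqrt\varepsilon$, so $a_y\Phi\in\mathcal N$. Also $\omega\Phi_0\in\mathcal N$ by Lemmas 5.2 and 5.3. By (5.4), the terms containing $\Pi',\Sigma',q'$ give $-\iint\mathfrak D$, where
$$\mathfrak D=\tfrac43D\psi_y^2+D|\beta_y|^2+\bar\kappa\bar p\,\zeta_y^2.$$
The term $\bar s_t\theta_{\rm rel}$, and the terms $\omega\mathcal B+\mathcal I$ from (5.5), are negligible.

*(b) The weight.* We have $a_t=-\dot Xa_y+O(|\dot\varepsilon|/\sqrt\varepsilon)$. The last term has a time integral $O(\mathcal E)$, so its contribution is negligible. On $y\ge X/2$,
$$\mathcal H=\frac{\psi^2+|\beta|^2}2+\frac{(p-\tilde p)^2}{2c^2}+\frac{\theta_+\sigma^2}5+O\big((\varepsilon+|\Phi|)|\Phi|^2\big).$$
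Consequently,
$$\dot X\mathcal H-\psi(p-\tilde p)\ge C^{-1}|\Phi^\perp|^2-C(\varepsilon+\|\Phi\|_\infty)|\Phi|^2.$$
The cubic term is harmless, because
$$\|\Phi\|_\infty\int a_y|\Phi|^2\lesssim\|\Phi\|_\infty^2\,\varepsilon^{-1/2}\int\varrho|\Phi|\lesssim\mathcal E\,\|\Phi_y\|\,\|\varrho^{1/2}\Phi\|.$$
Thus the weight contributes at most $-C^{-1}\iint\varepsilon^{-1/2}\varrho|\Phi^\perp|^2$.

*(c) The errors of the ansatz.* These are
$$-\psi e_2+(p-\tilde p)e_1+\tfrac43\psi(D\tilde u_y)_y+\tfrac25(1-e^{-\zeta})(\bar\kappa\tilde p_y)_y.$$
By Lemma 2.1(ii) and (5.7), their principal part is
$$-2\mathfrak u\gamma\varrho\psi+\mathfrak u\psi\varrho_y\Big(2\nu-\frac43D_+-\frac{4\kappa_+}{15v_+}\Big).$$
The bracket vanishes by (2.1). By (3.4), the first term integrates to $-2\int\varepsilon\bar\psi^2dt$.

Since $|\varrho_y|\lesssim\varepsilon\varrho$, the remainder is bounded by
$$(\varepsilon+|\gamma|)\varrho\,\big(|\Phi^\perp|+\varepsilon|\Phi|+|\Phi|^2\big)+\sqrt\varepsilon\,|\gamma|\varrho|\Phi|+\mathcal I|\Phi|.$$
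For its first term,
$$\iint\varepsilon\varrho|\Phi^\perp|\le\mathcal E\Big(\int\varepsilon^{7/2}dt\Big)^{1/2}\lesssim\Lambda^{-1/8}\mathcal E.$$
The other terms are negligible by (5.1), by $\varepsilon\gamma^2\lesssim\|\varrho^{1/2}\Phi\|^2$, and because $\varepsilon(\varepsilon+|\gamma|)\varrho\in\mathcal I$.

*(d) Compression.* We use $\tilde v_t=\tilde u_y+e_1$, the lower bound for $\tilde u_y$ in Lemma 2.1, and $p_{\rm rel}\ge0$. They show that $-\tilde v_tp_{\rm rel}$ contributes at most $\iint\mathfrak u\varrho\,p_{\rm rel}$.

At the right state, $p_{vv}/(2c^2)=1/\mathfrak u$. Also $v-\tilde v=-\psi/c$, up to the errors in (5.7). So this bound equals
$$\iint\varrho\psi^2=\int\varepsilon\bar\psi^2dt+\iint\varrho(\psi-\bar\psi)^2.$$

*(e) Conclusion.* The first nonzero eigenvalue of Legendre's operator $-\partial_HH(1-H)\partial_H$ on $(0,1)$ is $2$. As in [14], we take $H$ as the independent variable and obtain
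$$\int\varrho(f-\bar f)^2dy\le\nu\int f_y^2\,dy,\qquad \bar f=\varepsilon^{-1}\int\varrho f\,dy.$$
Apply this to $\psi$ and $\zeta$, extended as constants for $y\le X/2$. By (5.7) and (2.1),
$$\iint_{y\ge X/2}\mathfrak D\ge\frac1\nu\Big(\frac43D_++\frac{4\kappa_+}{15v_+}\Big)\iint\varrho(\psi-\bar\psi)^2=2\iint\varrho(\psi-\bar\psi)^2,$$
up to negligible terms. The two shocks use disjoint half-lines, so three quarters of the dissipation absorb (d) for both, with a margin.

Adding (a)–(d) over $[0,t]$, for each $t\le T$, shows that
$$\sup_t\int\mathcal H+\iint\Big(\mathfrak D+\varepsilon^{-1/2}\varrho|\Phi^\perp|^2+\varrho(\psi-\bar\psi)^2\Big)+\int\varepsilon\bar\psi^2dt$$
is negligible. Since $|\Phi|\lesssim|\psi|+|\Phi^\perp|$, the lemma follows. ∎

*Proof of Proposition 3.2.* Since $\phi_y=\frac52\zeta_y-\sigma_y$, Lemmas 5.1–5.4 show that every term of $\mathcal E^2$ is negligible. Taking $\eta=1/2$ gives $\mathcal E\le C\delta$.

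It remains to improve (2.6). By (2.7),
$$\frac d{dt}\Big(\frac{2cA^2}\varepsilon-\frac{\tau\varepsilon^2}2\Big)=-\varepsilon\gamma,\qquad \int_0^t\varepsilon|\gamma|\,dt'\lesssim\mathcal E\Big(\int_0^t\varepsilon\,dt'\Big)^{1/2}\lesssim\frac{\mathcal E}{\varepsilon_*}.$$
Also $\varepsilon(0)=A\Lambda^{-1/2}(1+O(\Lambda^{-1/4}))$. Thus the ratio $\lambda=\varepsilon/\varepsilon_*$ satisfies
$$\frac{2cA^2}\lambda-\frac{\tau\varepsilon_*^3}2\lambda^2=2cA\,\Lambda^{1/2}\varepsilon_*+O(\mathcal E).$$
Both $\tau\varepsilon_*^3$ and $(\Lambda^{1/2}\varepsilon_*)^3$ lie in $(0,1]$, and at least one of them is $\ge1/2$. For small $\mathcal E$, this confines $\lambda$ to a compact subset of $(0,\infty)$ that depends only on $c$ and $A$. We fix $K_0$ from this set first, and choose $e_0$ afterwards. ∎

## 6. Large-Time Behavior

**Proof of Theorem 1.2.** At $t=0$, the coordinates $y$ and $\bar y$ are both comparable to $x_3$, and $|y-\bar y|\lesssim\delta_0|x_3|^{1/2}$. So the layers evaluated at $y$ and at $\bar y$ differ by at most
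$$C\delta_0|x_3|^{1/2}\Lambda^{-1/2}e^{-x_3^2/(C\Lambda)},$$
which has $L^2$ norm $O(\delta_0)$. Moreover, $\|(\tilde p-\bar p,\tilde u)(0)\|^2\lesssim\Lambda^{-1}\Lambda^{3/4}$. Hence $\|\Phi(0)\|\lesssim\delta$, and $\mathcal E\lesssim\delta$ initially.

As long as $\mathcal E\lesssim\delta$, the state $U$ stays in the interior of $K$. Proposition 3.1 then restarts the solution, with $U_*$ a mollification of $U(t)$ at unit scale. The quantity $\mathcal E$ is continuous in $T$. Proposition 3.2 therefore gives a global solution with $\mathcal E\le C\delta$ for $T=\infty$. Since
$$|F-M^{\rm vs}|\lesssim|G|+|\mathbf W^\sharp|+|\Phi|+\varepsilon_*,\tag{6.1}$$
the first estimate in (1.4) follows.

By the conservation laws, $\Phi$ and $\mathbf W^\sharp$ are Lipschitz in time with values in $L^2$. They are also bounded in $H^2$. So $\|\Phi_y\|^2$ and $\|\mathbf W^\sharp\|_{H^1}^2$ are uniformly continuous and integrable in time, and they tend to zero.

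By (3.2), the derivative of the integrable function $\|G_1\|^2$ is bounded above by $C(\|G_1\|_+^2+\|S\|_-^2)$, which is integrable. Hence $\|G_1\|\to0$, and
$$\|G\|\lesssim\|G_1\|+\|\nabla\mathbf W^\sharp\|+\|\Phi_y\|+\tau^{-1/4}\to0.$$
Interpolating with the uniform Sobolev bounds, we see that the right side of (6.1) tends to zero uniformly in $x$.

Finally, $G$, $\mathbf W^\sharp$ and $\Phi$ are bounded in $L^2$, while (2.7) gives
$$\int_{\sqrt\tau}^XB^2dy=\int_{B(t,\sqrt\tau)}^\varepsilon\Big(\tau B^2+\frac{2cA^2}B\Big)dB=\frac{cA^2}3\log t+O_\Lambda(1).$$
This proves the last assertion. ∎

## Appendix A. Prandtl Number and Existence of the Viscous Wave

*Proof of Lemma 1.1(i).* We use two-sided variational bounds. Let $M=M[1,0,1]$ and $\Delta f=f'+f_*'-f-f_*$. Define
$$\mathsf D_j(f,\varphi)=\frac1{16\pi}\iiint|\xi-\xi_*|^jMM_*\,\Delta f\,\Delta\varphi\,de\,d\xi_*\,d\xi,\qquad \mathsf D_j(f)=\mathsf D_j(f,f).$$
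The coefficients $\mu_0$ and $\kappa_0$ equal
$$\mathsf T(f)=\sup_\varphi\frac{\big(\int f\varphi M\big)^2}{\mathsf D_1(\varphi)}$$
for $f=\xi_1\xi_2$ and $f=\frac12\xi_1(|\xi|^2-5)$, respectively. For these two functions, $\int f^2M$ equals $1$ and $\frac52$. Averaging $\Delta f$ in $e$ and $\xi_*$ gives
$$\mathsf D_0(f,\varphi)=\lambda_f\int f\varphi M,\qquad \lambda_f=\tfrac12\ \text{ and }\ \tfrac13,\ \text{ respectively.}$$

In both cases $\Delta f$ is homogeneous of degree two in $\xi-\xi_*$. Hence $\mathsf D_j(f)=m_j\mathsf D_0(f)$, where $m_j$ is the $j$-th moment of the probability density on $(0,\infty)$ proportional to $x^6e^{-x^2/4}$. We test with $\varphi=f$ for a lower bound, and use $\mathsf D_0(f,\varphi)^2\le\mathsf D_{-1}(f)\mathsf D_1(\varphi)$ for an upper bound. This gives
$$\frac1{m_1}\le\frac{\lambda_f\mathsf T(f)}{\int f^2M}\le m_{-1},\qquad m_1m_{-1}=\frac{256}{75\pi}<1.0866.$$
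Therefore $2k/3$ lies between $1/1.0866$ and $1.0866$. ∎

*Proof of Lemma 1.1(ii).* Let $h_\pm=\frac52\theta_\pm$ and $\mathsf I=[\min h_\pm,\ \max h_\pm+4w_0^2]$. Given a continuous function $h:\mathbb R\to\mathsf I$, form $D$ and $\Gamma$. Put $g=C\Gamma^{-k}$ and $w'=g/D$, normalized so that $w(\pm\infty)=\pm w_0$. Solve
$$k(\Gamma D\check h')'=-\Gamma g^2/D,\qquad \check h(\pm\infty)=h_\pm,$$
by quadrature. The right side is integrable, so $|\check h'|\lesssim\Gamma^{-1}$, uniformly in $h$. By the minimum principle, $\check h\ge\min h_\pm$.

For the upper bound, take $w$ as the independent variable, following Crocco. Since $g_w=-r/2$, the function $g$ is concave. If $\check h$ has an interior maximum at $w_1$, then for $w>w_1$,
$$-k\check h_w=\int_{w_1}^w\Big(\frac{g(w'')}{g(w)}\Big)^{1-1/k}dw''\le2w_0\Big(\frac{2w_0}{w_0-w}\Big)^{1-1/k}.$$
Integration gives $\check h\le h_++4w_0^2$.

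So $h\mapsto\check h$ is a continuous compact map of the closed convex set $C(\mathbb R;\mathsf I)$, with the supremum norm, into itself. Schauder's theorem gives a fixed point. Smoothness and the decay of higher derivatives follow from (4.4). ∎

## Appendix B. Estimates of the Collision Operator

*Proof of Lemma 3.3.* Write
$$Q(F,F)=Q^+(F,F)-\mathsf n[F]F,\qquad \mathsf n[F]=\int|\xi-\xi_*|F_*\,d\xi_*.$$
The bilinear gain term $Q^+$ is symmetric, by the substitution $e\to-e$. We use the argument behind Young's inequality in [1].

Fix $\xi_*$ and let $o=|\xi'-\xi_*|/|\xi-\xi_*|\in[0,1]$. Then $de/4\pi$ is $2o\,do$ times the uniform measure on a circle. Averaging over such circles is a contraction on $L^2(\mathbb S^2)$, and dilation by $o$ costs a factor $o^{-3/2}$. Hence, for $j\ge0$,
$$\iint o^j|f(\xi)\varphi(\xi')|\,\frac{de}{4\pi}\,d\xi\le\frac2{j+1/2}\|f\|_{L^2_\xi}\|\varphi\|_{L^2_\xi}.\tag{B.1}$$
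We have $\langle\xi'\rangle^{N-1/2}|\xi-\xi_*|\lesssim\langle\xi\rangle^{N+1/2}+\langle\xi_*\rangle^{N+1/2}$. So (B.1) with $j=0$, together with symmetry, gives the bilinear estimate for $Q^+$. The estimate of the loss term is immediate.

Now take $j=N-\frac12$. From $\langle\xi'\rangle\le o|\xi|+3\langle\xi_*\rangle$ we get
$$\langle\xi'\rangle^j|\xi-\xi_*|\le2o^j\langle\xi\rangle^{j+1}+C\langle\xi\rangle^j\langle\xi_*\rangle^{j+1}.$$
By (B.1) and $N\ge10$,
$$\big|2Q^+(M,f)-M\mathsf n[f]\big|_-\le\frac8N\rho|f|_++C|f|\le\frac45\rho|f|_++C|f|.\tag{B.2}$$
Jensen's inequality gives $\mathsf n[M]\ge\rho\langle\xi\rangle-C$. Thus $\langle Lf,f\rangle\le-\frac16\rho|f|_+^2+C|f|^2$. The last term is absorbed by the first for large $|\xi|$, and by $\mathcal C$ elsewhere. ∎

*Proof of Lemma 3.4.* Let $\mathsf T=\partial_t+\xi\cdot\nabla$ and $\mathcal L=M^{-1/2}LM^{1/2}$. Let $\mathbf P$ be the orthogonal projection in $L^2_\xi$ onto the kernel of $\mathcal L$. The classical spectral gap [3] states that, uniformly for $U\in K$,
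$$-(\mathcal L\varphi,\varphi)_{L^2_\xi}\gtrsim\|(I-\mathbf P)\varphi\|_{L^2_\xi}^2.$$
Following [2, 9], write $f=f_1+\sqrt Mf_2$, where
$$\mathsf Tf_1=(L-\mathcal C)f_1-f_2\,\mathsf T\sqrt M+S,\qquad \mathsf Tf_2=\mathcal Lf_2+M^{-1/2}\mathcal Cf_1,$$
with $f_1(0)=f(0)$ and $f_2(0)=0$. The couplings are bounded operators. The system is therefore solvable by iteration, using (B.2), and the sum equals $f$ by uniqueness.

Let $\|\cdot\|_0$ be the unweighted $L^2_{x,\xi}$ norm. Then
$$\begin{aligned}
\frac d{dt}\|f_1\|^2+C^{-1}\|f_1\|_+^2&\lesssim\eta^2\|f_2\|_0^2+\|S\|_-^2,\\
\frac d{dt}\|f_2\|_0^2+C^{-1}\|(I-\mathbf P)f_2\|_0^2&\lesssim\eta\|f_2\|_0^2+\eta^{-1}\|f_1\|^2.
\end{aligned}$$
Moreover, $\|\mathbf Pf_2\|_0\lesssim\|Pf\|+\|f_1\|$. Add a large multiple of $\eta^{-1}$ times the first inequality to the second, and integrate in time. The result follows from $\|(I-P)f\|_+\lesssim\|f_1\|_++\|(I-\mathbf P)f_2\|_0$. ∎

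*Smoothness of $G_0$.* Near a given state, fix a Maxwellian $M_1$ of slightly higher temperature. The operator $2Q(M_1,\cdot)$ is an isomorphism between the microscopic subspaces of $L^2(\langle\xi\rangle M_1^{-1}d\xi)$ and $L^2(\langle\xi\rangle^{-1}M_1^{-1}d\xi)$, by [3]. The map $Q$ is bounded and bilinear from the first space to the second, by [8]. Hence $L$ is a small perturbation of this isomorphism and is smooth in $U$. So is $L^{-1}\mathcal A_U$.

*Proof of Proposition 3.1.* Let $M_*=M[U_*]$. Starting from $F^0=M_*$, solve
$$(\mathsf T+\mathsf n[F^i])F^{i+1}=Q^+(F^i,F^i),\qquad F^{i+1}(0)=F_0.$$
This scheme preserves nonnegativity. The differences $f^i=F^i-M_*$ satisfy
$$(\mathsf T+\mathsf n[M_*])f^{i+1}=2Q^+(M_*,f^i)-M_*\mathsf n[f^i]+Q^+(f^i,f^i)-\mathsf n[f^i]f^{i+1}-\xi\cdot\nabla M_*.$$
We estimate them in the norm whose square is
$$\sum_{|\alpha|\le3}\int_0^1e^{-2\lambda t}\int_\Omega\big(\rho_*|\partial^\alpha f|_+^2+\lambda|\partial^\alpha f|^2\big)dx\,dt.$$
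For $\lambda$ large, (B.2) bounds the linear part of the iteration by $9/10$. The commutators and the quadratic terms carry a factor $O(\delta')$, by Lemma 3.3. The same energy inequality keeps $\sup_t\|f^i\|_{H^3}\lesssim\delta'$, and the iteration contracts. Uniqueness follows from the $L^2$ estimate for the difference of two solutions. ∎
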